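\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\begin{center}
{\bf {\LARGE Symplectic singularities of\\[2mm] bounded embedding codimension}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{abstract}
We prove that the dimension of an indecomposable symplectic singularity is bounded by a function of its embedding codimension. If the Milnor numbers of its Kleinian slices are bounded as well, only finitely many singularities remain. In particular, there are only finitely many indecomposable terminal symplectic singularities of each embedding codimension. The singularities need not be complete intersections or admit symplectic resolutions.
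\end{abstract}

\section{Introduction}\label{1}

Varieties are complex unless another field is named. Following Beauville \cite{B}, we call a normal variety {\em symplectic} if its smooth locus carries a symplectic form $\omega$ which stays regular on a resolution. By Kaledin \cite{K}, such a variety has finitely many symplectic leaves, and its completion at a point is the product of the leaf and a transversal slice. The slices to the leaves of codimension two are Kleinian singularities, and we call them the {\em Kleinian slices}. A symplectic singularity $(X,x)$ is {\em indecomposable} if $\{x\}$ is a leaf. Its {\em embedding codimension} is
$$c(X)=\dim T_xX-\dim X.$$

Symplectic singularities of small embedding codimension are hard to find. For $c=1$, Lehn, Namikawa, Sorger and van Straten \cite{LNSvS} asked whether the only indecomposable conical ones are the Kleinian singularities and the Slodowy slices found in \cite{LNS}, namely a series $X_n$ of fourfolds and one sixfold. Yamagishi \cite{Y} proved this in dimension four. In arbitrary dimension, Namikawa showed that the homogeneous symplectic complete intersections are the nilpotent cones \cite{N1}. He also showed that there are finitely many conical symplectic varieties once the dimension and the degrees of the generators are both bounded \cite{N2}.

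Behind the question of \cite{LNSvS} lies a more general one: can a symplectic singularity have large dimension and small embedding codimension? Our main result says that it cannot.

\begin{thm}\label{main}
For every $c$ there is a number $B(c)$ such that every indecomposable symplectic singularity of embedding codimension at most $c$ has dimension at most $B(c)$.
\end{thm}

The series $A_n$, $D_n$ and $X_n$ show that infinitely many singularities can still occur. The second theorem says that growing Kleinian slices are the only source of such series.

\begin{thm}\label{finite}
Fix $c$ and $\mu$. Up to formal isomorphism, there are only finitely many indecomposable symplectic singularities, of all dimensions together, whose embedding codimension is at most $c$ and whose Kleinian slices have Milnor number at most $\mu$. In particular, there are only finitely many indecomposable terminal symplectic singularities of embedding codimension $c$.
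\end{thm}

The nilpotent cone of $\mathfrak{sp}_{2c}$ shows that $B(c)\ge 2c^2$. Our proof is by contradiction. It gives no value for $B(c)$, and it does not produce the list asked for in \cite{LNSvS}. It relies on two recent preprints: Xu and Zhuang proved that every symplectic singularity is formally conical \cite{XZ2}, and Odaka proved that it is a hyperk\"ahler cone \cite{O}. Both continue the work of Namikawa and Odaka \cite{NO}.

The proof of Theorem \ref{main} has three parts. In Section \ref{2} we choose a grading in which $\omega$ has weight $2$. If $d_1,\dots,d_N$ are the degrees of the minimal generators, then $\sum(d_i-1)\ge N$. We show that this sum does not change when $X$ is replaced by the slice to a minimal leaf, provided that the embedding codimension does not change (Lemma \ref{conserve}). This would bound the dimension if the degrees of low-dimensional slices were bounded, but they are not. For example, $X_n$ has degrees $(2,2,2,2n-1,2n-1)$, and its slice $D_{n+1}$ has degrees $(4,2n-2,2n)$. Here, however, the generators of bounded degree contribute $3$ to both sums. The rest of the proof shows that this is a general phenomenon.

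In Section \ref{3} we study a sequence of cones in a fixed $\C^N$ whose degrees may be unbounded. The generators of bounded degree define a map whose general fibre is an algebraic torus, and we prove that the dimension of this torus is at most $c$ (Proposition \ref{rank}). In \S\ref{4.1} we deduce that, in a long chain of slices, the contribution of the bounded degrees is eventually conserved. A closer look at the degenerations of the torus gives Theorem \ref{finite} in \S\ref{4.2}.

The limits in Section \ref{3} are the generic limits of de Fernex--Musta\c{t}\u{a} \cite{dFM} and Koll\'ar \cite{Ko}. The treatment of the torus is modelled on Coulomb branches \cite{BFN}: formula (\ref{norm}) imitates the monopole formula of \cite{CHZ}, and the segments of Lemma \ref{segment} play the role of the polyhedral coefficients of \cite{AH}.
\\

\noindent
\underline{Convention}\\
For a 1-form $\beta$ we define the vector field $X_\beta$ by $\omega(-,X_\beta)=\beta$, and $X_{df}=\{f,-\}$. Let $v$ be a divisorial valuation with uniformizer $\tau$. A rational form is {\em logarithmic} along $v$ if it lies in the algebra generated by the regular forms and $d\tau/\tau$. The {\em log order} of a form $\gamma$ is $jv(\tau)$, where $j$ is the largest integer such that $\tau^{-j}\gamma$ is logarithmic. In dimension $2n$, the log order of $\omega^n$ is the log discrepancy of $v$.

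\section{Conical symplectic varieties and their leaves}\label{2}

\subsection{Standard gradings}\label{2.1}

A symplectic variety $X=\Spec R$ is {\em conical} if $R=\bigoplus_{d\ge0}R_d$ with $R_0=\C$ and $\omega$ is homogeneous. We write $\m$ for the ideal of the origin and $\xi$ for the Euler vector field.

\begin{dfn}
An indecomposable conical symplectic variety is standard if $\omega$ has weight $2$ and the following hold.\\
{\rm(S1)} The valuation at the origin defined by the grading minimizes the normalized volume.\\
{\rm(S2)} $R_1=0$.\\
{\rm(S3)} For $h\in R_2$, the operator $\{h,-\}$ has trace zero on each graded piece of $\m/\m^2$.
\end{dfn}

Namikawa and Odaka \cite{NO} constructed an action of $Sp(1)$ on the smooth locus under additional hypotheses, and conjectured that it always exists. For the next proposition an action on a dense open set is enough, and we derive it from the estimates of \cite{O}.

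\begin{prop}\label{standard}
Every symplectic singularity is formally Poisson isomorphic to $\C^{2m}\times W$ with $W$ standard.
\end{prop}

{\em Proof.} By \cite{XZ2}, the singularity is formally conical, and a germ has at most one symplectic structure up to isomorphism. Splitting off symplectic planes as in \cite[Lemma 2.5]{LNSvS}, we may assume that it is indecomposable.

By \cite[Theorem 1.1, Corollary 1.3 and \S2]{O}, it is the vertex of a K-polystable cone $X=\Spec R$ of dimension $2n$. The degrees are a priori real, and $\omega$ has weight $2$. Moreover $X_{\rm reg}$ has a Ricci-flat K\"ahler cone metric $g$, with radius $\rho$, such that:\\
(a) the potential $\rho^2$ extends to a locally bounded plurisubharmonic function on $X$, and the sets $\{\rho\le \mathrm{const}\}$ are relatively compact in $X$;\\
(b) holomorphic $p$-forms of weight $p$ are parallel, so that $g$ and $\omega$ determine a hyperk\"ahler structure $I_1,I_2,I_3$, where $I_1$ is the given complex structure;\\
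(c) $g$ is invariant under the compact part of a chosen maximal torus $T$ of graded Poisson automorphisms;\\
(d) on each annulus, $g$ is bounded below by a smooth metric of a log resolution multiplied by a power of the norm of the equation of the exceptional divisor \cite[\S2.3]{O}.

Let $f_i$ generate the ideal of the singular locus, and put $v=\log\sum|f_i|^2$. By (d), the function $e^{pv}$ has bounded gradient on $Q=\{1\le\rho\le2\}\subset X_{\rm reg}$ for some $p>0$. We claim that
\begin{equation}\label{energy}
\int_{Q\cap\{v>-j\}}|\nabla v|^2=o(j)\qquad(j\to\infty)
\end{equation}
(cf.\ \cite[\S2.4]{O}). On a log resolution of the ideal we have $dd^cv=[D]+\kappa$, where $D$ is exceptional and $\kappa$ is smooth. The Bedford--Taylor product $\Theta=(dd^c\rho^2)^{2n-1}$ has no mass on $D$ (see \cite[Chapter III]{Dem}). Also $[D]\wedge\Theta=0$, since the image of $D$ in $X$ has dimension at most $2n-2$. Take a smooth convex function $\chi$ which is constant near $-\infty$, is the identity near $+\infty$, and satisfies $\chi''>0$ on $[-1,0]$. The functions $\chi(v+j)-j$ decrease to $v$, so
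$$\chi'(v+j)\,\kappa\wedge\Theta+\chi''(v+j)\,dv\wedge d^cv\wedge\Theta\longrightarrow dd^cv\wedge\Theta=\kappa\wedge\Theta .$$
The first term alone has this limit. Hence the integral of $|\nabla v|^2$ over $Q\cap\{-j-1\le v\le -j\}$ tends to zero, and (\ref{energy}) follows.

The Killing fields $\xi_i=I_i(\rho\partial_\rho)$ preserve $\rho$ and span a copy of $\mathfrak{sp}(1)$, and $\xi_1$ is complete. For $a\in\mathfrak{sp}(1)$ let $e^ax$ be the time-one flow of $x$, when it exists in $X_{\rm reg}$. For $x\in Q$, let $\Delta_x$ be the largest open disc about $0$ in $\mathbb{R}\xi_2+\mathbb{R}\xi_3$, of radius at most $1$, on which $e^ax$ is defined.

Suppose that the radius is less than $1$. Then some boundary point $a_0$ gives a flow line which runs into the singular locus. The map $a\mapsto e^ax$ has bounded derivative, so
$$p\,v(e^ax)\le\log|a-a_0|+\mathrm{const}\qquad(a\in\Delta_x).$$
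The Cauchy--Schwarz inequality on the rays of a sector with vertex $a_0$ shows that the Dirichlet integral of $\max(v(e^ax),-j)$ over $\Delta_x$ is at least $c_0j$ for large $j$, where $c_0>0$ is independent of $x$. Each map $x\mapsto e^ax$ is injective and preserves the volume on its domain. Integrating over $x$, we see from Fatou's lemma and (\ref{energy}) that $\Delta_x$ has radius $1$ for almost every $x$. By dilation this holds on all of $X_{\rm reg}$.

Let $\mathcal{L}_x\subset Sp(1)\times X_{\rm reg}$ be the leaf through $(1,x)$ of the diagonal action of $\mathfrak{sp}(1)$, with the metric pulled back from $Sp(1)$. As $\xi_1$ is complete, there is $\epsilon>0$ such that the $\epsilon$-ball about $(1,x)$ is relatively compact in $\mathcal{L}_x$ for almost every $x$. If $\mathcal{L}_x$ is incomplete, this property fails at $e^ax$ for a nonempty open set of $a\in\mathfrak{sp}(1)$. By Fubini's theorem, $\mathcal{L}_x$ is complete for almost every $x$, and then it maps isomorphically onto $Sp(1)$. So $Sp(1)$ acts on a dense open subset of $X_{\rm reg}$. In particular $e^{2\pi\xi_1}=1$, and the degrees are integers. K-polystability gives (S1) \cite{LX}.

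The element $\sigma=e^{\pi\xi_2/2}$ sends $I_1$ to $-I_1$. A function $f\in R_d$ is an eigenfunction of $\xi_1$ killed by $\xi_2+i\xi_3$, so it is an extremal vector of an irreducible representation of dimension $d+1$. Thus $f\circ\sigma$ is a constant multiple of $(\xi_2-i\xi_3)^df$, and it extends smoothly to $X_{\rm reg}$. By normality, $f\mapsto\overline{f\circ\sigma}$ is an antilinear automorphism of the graded ring $R$. By (c) it changes the sign of every $T$-weight. So the $T$-weights on each $(\m/\m^2)_d$ sum to zero, which gives (S3).

Finally, let $0\ne f\in R_1$. Then $df$ is parallel by (b). The conjugate of $I_2df$ is a parallel holomorphic 1-form, so it equals $df'$ with $f'\in R_1$. The bracket $\{f,f'\}$ is a nonzero constant, contrary to indecomposability. This gives (S2).
\qed

\begin{lem}\label{lct}
Let $X=\Spec R$ be standard.\\
{\rm(1)} Every automorphism of the completion $\hat R$ preserves the ideals $\hat R_{\ge d}$.\\
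{\rm(2)} If $0\ne f\in R_{\le d}$, then $(X,\frac1d\,\mathrm{div}f)$ is log canonical.
\end{lem}

{\em Proof.} The divisorial valuations at the origin and their normalized volumes depend only on $\hat R$. So (1) follows from the uniqueness of the minimizer \cite{XZ1}.

For (2), let $\dim X=2n$. The quotient $(X\setminus0)/\C^*$ with its orbifold boundary is a K-semistable log Fano pair \cite{LX}. It has dimension $2n-1$ and anticanonical class $\OO(2n)$, and its $\alpha$-invariant is at least $1/2n$ \cite{BJ}. For homogeneous $f$ this gives (2) away from the origin. It then holds at the origin too, since the grading valuation has log discrepancy at least $2n-1$ for the pair. The action of $\C^*$ degenerates any $f$ to its top component while moving any given point to the origin. So the general case follows from the semicontinuity of log canonical thresholds.
\qed

\subsection{Minimal leaves}\label{2.2}

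Let $X\subset\C^N$ be standard, with minimal generators $x_1,\dots,x_N$ of degrees $d_1,\dots,d_N$. A leaf $L\ne\{0\}$ is {\em minimal} if $\bar L=L\cup\{0\}$. Then $[L/\C^*]$ is a compact orbifold. We write $\OO(-d)$ for the equivariant line bundle with a generator of degree $d$. Let $\dim L=2m$, and let $W$ be a standard model of the slice to $L$, with generators of degrees $d'_j$. By semicontinuity, $c(W)\le c(X)$.

\begin{lem}\label{step}
We have $\dim X\le5\dim W+4c(X)$.
\end{lem}

{\em Proof.} Put $q=N-2m=\dim W+c(X)$ and $a_i=d_i-1>0$. We must show that $2m\le4q$. On $[L/\C^*]$ there is an exact sequence
$$0\to T_L(-1)\to\textstyle\bigoplus\OO(a_i)\to\mathcal{N}\to0$$
with $\rk\mathcal{N}=q$. The first bundle is symplectic, so its odd rational Chern classes vanish. Let $h=c_1(\OO(1))$, and define $b_1,\dots,b_q\in\C$ by
$$\prod_j(1+b_jt)=\sum_{l<2m}\frac{c_l(\mathcal{N})\,h^{2m-1-l}}{h^{2m-1}}\,t^l .$$
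Modulo $t^{2m}$, this is the product of $\prod(1+a_it)$ and an even polynomial. Taking logarithms, we get $\sum a_i^l=\sum b_j^l$ for odd $l<2m$.

Suppose that $2m>4q$. Then $\sum a_iG(a_i^2)=\sum b_jG(b_j^2)$ for every polynomial $G$ of degree at most $2q$. Taking for $G$ the square of the real polynomial $\prod(y-b_j^2)$, we see that every $a_i^2$ is one of the $b_j^2$. Now take $G$ with $G(a_i^2)=1/a_i$ which vanishes at the remaining $b_j^2$. This gives $N\le q$, which is false.
\qed

\vspace{3mm}

Let $L^\circ\subset L$ be a $\C^*$-stable open set. Fix a nonconstant map from a smooth projective curve to $[L^\circ/\C^*]$. The {\em degree} of an equivariant bundle on $L^\circ$ will mean its degree on this curve divided by that of $\OO(1)$.

Let $A\subset R$ be a graded Poisson subalgebra whose Hamiltonian fields span $T_L$ on $L^\circ$. We consider equivariant bundles with a compatible action of the Lie algebra $\C\xi\ltimes A$. Examples are $\Omega=\Omega_X|_L$ with the Lie derivative, and $\OO(d)$ with $A$ killing the generator. Since the action on $L^\circ$ is transitive, invariant coherent subsheaves are subbundles.

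\begin{lem}\label{zero}
Let $\mathcal{M}$ be such a line bundle. Assume that every field $a\xi+X_{df}$ $(a\in\C,\ f\in A)$ which vanishes at a point acts as zero on the fibre there. Then $\deg\mathcal{M}=0$.
\end{lem}

{\em Proof.} The action defines a holomorphic connection on $\mathcal{M}$. The derivative along $\xi$ is the one given by the $\C^*$-action, so the connection descends to $[L^\circ/\C^*]$. A line bundle with a holomorphic connection on a compact curve has degree zero.
\qed

\begin{lem}\label{conserve}
Assume that $c(W)=c(X)$. For each $e$, the differentials of the generators of $W$ of degree at least $e$ span an invariant subbundle $U_e\subset\Omega$. We have
$$\deg U_e=-\sum_{d'_j\ge e}d'_j\qquad\text{and}\qquad\sum_i(d_i-1)=\sum_j(d'_j-1).$$
\end{lem}

{\em Proof.} The hypothesis means that $\Omega=\bigoplus\OO\,dx_i=\bigoplus\OO(-d_i)$. Identify the completion of $X$ at $x\in L$ with that of $\C^{2m}\times W$. Two identifications differ by an automorphism preserving $\C^{2m}\times0$. Composing it with the inclusion of $\hat W$ and the projection to $\hat W$, we get an automorphism of $\hat W$ with the same action on the conormal space of $L$. By Lemma \ref{lct} (1), the space $U_e(x)$ is well defined. It is therefore carried along by the Hamiltonian flows and by $\C^*$, and $U_e$ is a holomorphic invariant subbundle.

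Let $\delta=a\xi+X_{df}$ vanish at $x$, with $f\in R$. Give the coordinates of $\C^{2m}$ degree $1$, and let $\xi'$ be the Euler field of $\C^{2m}\times W$. Only the degree zero component of $\delta$ contributes to its traces on $U_e(x)$ and $\Omega(x)$. This component differs from $a\xi'$ by a symplectic vector field of degree zero, which is Hamiltonian. By (S2) its Hamiltonian is the sum of a quadratic form on $\C^{2m}$ and an element of $\C[W]_2$. By (S3), the two traces are
$$a\sum_{d'_j\ge e}d'_j\qquad\text{and}\qquad a\Big(2m+\sum_jd'_j\Big).$$
Now apply Lemma \ref{zero}, with $A=R$, to the corresponding twists of $\det U_e$ and $\det\Omega$.
\qed

\section{Sequences of conical symplectic varieties}\label{3}

Fix a nonprincipal ultrafilter on $\mathbb{N}$. We say {\em for almost all $k$} to mean for all $k$ in a member of the ultrafilter. A sequence of numbers is {\em bounded} if it is bounded on such a set, and {\em unbounded} otherwise. The letter $C$ denotes constants independent of $k$.

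Let $\K$ be the ultrapower of $\C$, an algebraically closed field. An object of finite type over $\K$ involves finitely many elements of $\K$, so it has a {\em specialization} over $\C$ for almost all $k$. Properties such as being reduced, irreducible, normal or dominant hold for it if and only if they hold for almost all specializations.

In this section $X_k=\Spec R_k$ is a sequence of standard varieties with fixed dimension $2n$ and fixed embedding dimension $N=2n+c$. We write $R_k=\C[x_1,\dots,x_N]/I_k$. The generator $x_i$ is {\em small} if its degree $d_i$ is bounded, and {\em large} otherwise. Let $\ell$ be the number of large generators.

\subsection{The limit variety}\label{3.1}

A sequence of complex power series has a coefficientwise {\em limit} in $\K[[x]]$. The limits of the sequences in $I_k\C[[x]]$ form an ideal. Let $\Gamma$ be the subgroup of the ultrapower of $\Z$ generated by $1$ and the $d_i$. Among the monomials of a given degree in $\Gamma$ none divides another, so there are finitely many of them. The limit ideal contains the homogeneous components of its elements. It is therefore generated by a $\Gamma$-homogeneous ideal $I_\infty\subset\K[x]$. Put
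$$R_\infty=\K[x]/I_\infty,\qquad X_\infty=\Spec R_\infty .$$
The limits of the brackets $\{x_i,x_j\}$ define a Poisson bracket of degree $-2$ on $R_\infty$. For example, the limit of the surfaces $xy=z^k$ is $xy=0$.

The small generators generate a Poisson subalgebra $A_\infty\subset R_\infty$. Its part of degree $d$ is the ultraproduct of the spaces $(R_k)_d$, so it is a domain. We call
$$r=2n-\dim A_\infty$$
the {\em rank} of the sequence.

The group $\Gamma/\Z$ is free, and no nonempty sum of large degrees lies in $\Z$. So we can choose homomorphisms $\eta,w:\Gamma\to\Z$ such that
$$\eta(1)=0,\quad\eta_i=\eta(d_i)>0\ \text{ for large }x_i,\qquad w(1)=1,\quad w_i=w(d_i)>0\ \text{ for all }i.$$
They define two gradings of $R_\infty$. We denote the Euler fields by the same letters.

\begin{lem}\label{reduced}
$X_\infty$ is reduced of pure dimension $2n$, and its Poisson structure is nondegenerate at the generic point of each component.
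\end{lem}

{\em Proof.} Choose general linear forms $y_1,\dots,y_{2n}$ for each $k$. Since $X_k$ has rational singularities, $\m^{2n}\subset(y)$ in $\hat R_k$ \cite{LT}. So $\hat R_k$ is free over $\C[[y]]$ of bounded rank $e$, with the same monomial basis for almost all $k$. The coordinates of an element modulo $(y)^j$ depend only on its class modulo $\m^{2nj}$. Hence $\hat R_\infty$ is free over $\K[[y]]$ with this basis, and its multiplication table is the limit of those of the $\hat R_k$.

Write $dy_1\wedge\dots\wedge dy_{2n}=J\omega^n$. Up to a constant, $J$ is the Pfaffian of $(\{y_i,y_j\})$. Its norm is a unit times the discriminant of $\hat R_k$ over $\C[[y]]$. Every extension $v$ of the order valuation of $\C[[y]]$ has log discrepancy $2n-v(J)>0$ on $X_k$. So the discriminant and the norm of $J$ have order less than $2ne$, and their limits are nonzero. Both claims follow.
\qed

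\vspace{3mm}

Thus each component of $X_\infty$ has a rational symplectic form $\omega$. We have $\omega=d\theta$, where $\theta=\frac12\iota_w\omega$.

\begin{lem}\label{arc}
Let $\kappa$ be a finitely generated field over $\K$, with specializations $\kappa_k$. Let $\gamma:\hat R_\infty\to\kappa[[\tau]]$ be a local homomorphism whose kernel is a minimal prime. Given $M$, for almost all $k$ there is $\gamma_k:\hat R_k\to\kappa_k[[\tau]]$ such that $\gamma_k(x_i)$ and $\gamma_k^*\omega$ agree modulo $\tau^M$ with the specializations of $\gamma(x_i)$ and $\gamma^*\omega$. In particular $\gamma^*\omega$ is regular.
\end{lem}

{\em Proof.} Take a linear form $z$ which generically generates $\hat R_\infty$ over $\K[[y]]$, and let $P$ be its characteristic polynomial. Then $P'(z)$ is not a zero divisor, so $\gamma(P'(z))$ has finite order $j$. The trace formula gives $P'(z)x_i=Q_i(z,y)$. The series $P$ and $Q_i$ are the limits of their analogues $P_k$ and $Q_{i,k}$ for $\hat R_k$.

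Truncate $\gamma(y)$ and $\gamma(z)$ modulo $\tau^{M'}$, where $M'>2j$, and specialize. For almost all $k$ the result solves $P_k=0$ modulo $\tau^{M'}$. By Hensel's lemma it can be corrected to an exact solution. The formulas $x_i=Q_{i,k}/P'_k$ then define $\gamma_k$, and it agrees with the specialization of $\gamma$ modulo $\tau^{M'-2j}$.

The coefficients of $J\omega$ in the basis $dy_i\wedge dy_{i'}$ are universal polynomials in the brackets of the $y_i$, and $\gamma(J)\ne0$. So the forms agree as well if $M'$ is large. Finally, $\gamma_k^*\omega$ is regular because $\gamma_k$ lifts to a resolution of $X_k$.
\qed

\vspace{3mm}

Let $\mathcal{F}$ be the increasing filtration of $R_k$ in which $x_i$ has weight $d_i-w_i$. This weight is zero for small generators and unbounded for large ones.

\begin{lem}\label{limit}
Let $Y$ be an irreducible component of $X_\infty$.\\
{\rm(1)} $Y$ dominates $\Spec A_\infty$.\\
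{\rm(2)} The form $\theta$ is logarithmic along every divisorial valuation of a finite extension of $\K(Y)$ which is nonnegative on $A_\infty$.\\
{\rm(3)} For almost all $k$, the Poisson algebra $\gr_{\mathcal F}R_k$ is the specialization of $R_\infty$.
\end{lem}

{\em Proof.} Let $\gamma_0:\K[Y]\to\kappa_0((\tau))$ be an injection with $\gamma_0(A_\infty)\subset\kappa_0[[\tau]]$. With new variables $u$ and $u'$, put
$$\gamma(x_i)=(u\tau)^{w_i}(u'\tau^p)^{\eta_i}\,\gamma_0(x_i)(\tau^3).$$
Here $p\ge0$ is so large that all these series vanish at $\tau=0$. The variables $u$ and $u'$ separate the bihomogeneous components. So the kernel of $\gamma$ on $\hat R_\infty$ is the ideal of $Y$, and Lemma \ref{arc} applies.

(1) Let $\gamma_0$ be the inclusion into $\kappa_0=\K(Y)$, and let $p=0$. Then $\gamma^*\omega^n$ has log order $2n$, and so has $\gamma_k^*\omega^n$ if $M$ is large. Let $0\ne f=(f_k)\in A_\infty$ have degree $d$. By Lemma \ref{lct} (2), $\gamma_k(f_k)$ has order at most $2nd$. Taking $M>2nd$, we get $\gamma(f)\ne0$.

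(2) Let $\gamma_0$ come from the completion at the valuation. Let $\theta'$ and $h'$ be the pullbacks of $\theta$ and $\theta(\eta)$ under $\gamma_0$, with $\tau$ replaced by $\tau^3$. Since $\theta(w)=0$, we have
$$\gamma^*\theta=(u\tau)^2\Big(\theta'+h'\Big(\frac{du'}{u'}+p\frac{d\tau}{\tau}\Big)\Big).$$
This form is regular, because it is the contraction of $\gamma^*\omega$ with $\frac12u\partial_u$. So $\tau^2h'$ is regular and $\tau^2\theta'$ is logarithmic. The log order of $\theta'$ is thus at least $-2$. It is three times that of $\theta$, so it is nonnegative.

(3) The ideal of $\gr R_k$ is spanned by the parts of lowest $w$-degree of the homogeneous elements of $I_k$. Suppose that a sequence of homogeneous polynomials has a nonzero limit. Then, for almost all $k$, the part of lowest $w$-degree is the specialization of the limit. So the ideal of $\gr R_k$ contains the specialization of $I_\infty$, which is radical.

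Conversely, take the arcs used in (1), and let $f\in I_k$. The lowest term of the equation $\gamma_k(f)=0$ says that the lowest part of $f$ vanishes on the specialization of $Y$. So the ideals are equal. Finally, for almost all $k$ the polynomial $\{x_i,x_j\}$ is the specialization of its limit plus terms of $w$-degree greater than $w_i+w_j-2$. So the brackets agree.
\qed

\vspace{3mm}

It follows that the algebra $A_k=\mathcal{F}_0R_k$ generated by the small generators is the specialization of $A_\infty$, and that $\gr R_k$ is torsion-free over it. Hence $A_k=R_k\cap\mathrm{Frac}A_k$. In particular $A_k$ and $A_\infty$ are normal.

\subsection{The generic fibre is a torus}\label{3.2}

Let $K=\mathrm{Frac}A_\infty$, and let $\ft\subset\Omega_{K/\K}\otimes\bar K$ be the kernel of the Poisson bivector of $A_\infty$. The $X_\beta$ with $\beta\in\ft$ are $\bar K$-linear derivations of $R_\infty\otimes_{A_\infty}\bar K$. They commute, since the Koszul bracket vanishes on $\ft$. They are locally finite, since they preserve the grading $\eta$.

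\begin{lem}\label{tori}
We have $\dim\ft=r$. Let $Z$ be an irreducible component of $\Spec(R_\infty\otimes\bar K)$. Then $\ft$ is the Lie algebra of a torus $G_Z$ acting faithfully on $Z$ with an open orbit. The cocharacter lattice of $G_Z$ has a basis $da_{Z,1},\dots,da_{Z,r}$, where the $a_{Z,i}\in\bar K$ are integral over $A_\infty$ and of degree $2$.
\end{lem}

{\em Proof.} Apply Lemma \ref{limit} (2) to the valuations trivial on $K$. It shows that $\theta|_Z$ is logarithmic on a smooth projective model of $Z$, so $\theta|_Z$ is closed \cite[3.2.14]{Del}. Thus the fibres are isotropic. This means that $\dim\ft=r$, and that the $X_\beta$ with $\beta\in\ft$ span $T_Z$ generically.

The smallest algebraic group $G_Z$ of automorphisms of $Z$ whose Lie algebra contains $\ft$ is linear and commutative. It has an open orbit, so it is isomorphic to this orbit, and its Lie algebra is $\ft$. Suppose that it has a factor $\mathbb{G}_a$, with coordinate $p$ and $\partial_p=X_\beta$. The field $p\partial_p$ is tangent to the divisor $p=\infty$, while $\omega(-,p\partial_p)=p\beta$ is not logarithmic there. This contradicts Lemma \ref{limit} (2). So $G_Z$ is a torus.

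Let $\zeta=X_\beta$ be a cocharacter. A rational tensor killed by $L_\zeta^2$ is killed by $L_\zeta$, because the logarithm is not a rational function. Since $L_\zeta\omega=-d\beta$ comes from $\bar K$, we get $d\beta=0$. Since $[\zeta,w]\in\ft$, we get $[\zeta,w]=0$, that is, $L_w\beta=2\beta$. Therefore $\beta=da$ with $a=\frac12\beta(w)=\theta(\zeta)$, and $w(a)=2a$.

Let $v$ be a divisorial valuation of a sufficiently large finite extension of $K$, nonnegative on $A_\infty$. Extend it by $v(\sum c_\lambda t^\lambda)=\min v(c_\lambda)$, where the $t^\lambda$ are the characters of the open orbit. The field $\zeta$ is tangent to the corresponding divisor, and $\theta$ is logarithmic along it. So $v(a)\ge0$, and $a$ is integral.
\qed

\vspace{3mm}

The field $\eta$ commutes with $\ft$ and has integral weights, so it is a cocharacter of every $G_Z$. Hence, on each component $Y$ of $X_\infty$,
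\begin{equation}\label{eta}
\eta=\{h_Y,-\},\qquad h_Y=\theta(\eta)\in\textstyle\sum_i\Z a_{Z,i},
\end{equation}
where $Z$ lies over $Y$. The conjugates of $h_Y$ have differentials in $\ft$. So the non-leading coefficients of its minimal polynomial over $K$ are homogeneous Casimir elements of $A_\infty$ of positive degree.

Let $K'$ be the Galois extension of $K$ generated by all the $a_{Z,i}$, and let $A'$ be the integral closure of $A_\infty$ in $K'$. The ring $A'$ is graded. The ring $R_\infty\otimes K'$ is the sum of its weight spaces for $\ft$, and these are compatible with the gradings.

{\em From now on we specialize these objects to almost all $k$, keeping their names. We write $R$, $A$ and $X$ for $R_k$, $A_k$ and $X_k$.}

\begin{lem}\label{fibre}
We have $R\otimes_AK'=K'[t_1^{\pm1},\dots,t_r^{\pm1}]$, where the $t_i$ are homogeneous weight vectors of $\ft$. Moreover
\begin{equation}\label{form}
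\omega=\sum_ida_i\wedge d\log t_i+\omega',
\end{equation}
where $\omega'$ is a form on $K'$. For each $Z$, the $a_i$ span the same $\mathbb{Q}$-vector space as the $a_{Z,i}$.
\end{lem}

{\em Proof.} As $\gr R$ is reduced, $K$ is algebraically closed in the normal domain $R\otimes K$. So $\Phi=\Spec(R\otimes\bar K)$ is a normal variety of dimension $r$. The algebra $\ft$ preserves the finite-dimensional spaces $\mathcal{F}_jR\otimes\bar K$, and it spans $T_\Phi$ at every smooth point. So $\Phi_{\rm reg}$ is a principal homogeneous space under a commutative linear group with Lie algebra $\ft$. Being affine, it equals $\Phi$.

A nilpotent element of $\ft$ acts on $\gr R\otimes\bar K$ both nilpotently and semisimply, so it is zero. Hence the group is a torus. Its weights are those of $\gr R$, so they are defined over $K'$. Its character lattice contains that of $G_Z$ with finite index. This gives $t_i$ and $a_i$ with $t_i\partial_{t_i}=X_{da_i}$. The form $\omega'$ defined by (\ref{form}) is closed and is killed by contraction with these fields, so it comes from $K'$.
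\qed

\vspace{3mm}

Let $\Lambda=\Z^r$ be the character lattice, and put $a_\nu=\sum\nu_ia_i$ for $\nu\in\Lambda^*_{\mathbb Q}$. Let $\tilde R$ be the integral closure of $R$ in $K'[t^{\pm1}]$. Let $H$ be a prime divisor of $\Spec A'$, with valuation $v_H$, local ring $A'_H$ and uniformizer $\varpi$. Put $\mathfrak{p}=H\cap A$.

Since $R/A$ is torsion-free, $\varpi$ is not a unit of $R\otimes A'_H$. So some prime divisors $E$ of $\Spec\tilde R$ dominate $H$. We scale their valuations $v_E$ to extend $v_H$, and put
$$\nu_E=(v_E(t_i))_i\in\Lambda^*_{\mathbb Q},\qquad\ord_H=\min_Ev_E .$$

\begin{lem}\label{segment}
The vectors $\nu$ with $da_\nu|_H=0$ form a space of dimension at most one. This space contains all the differences $\nu_E-\nu_{E'}$.
\end{lem}

{\em Proof.} The module $\ft\cap\Omega_{A_{\mathfrak p}}$ is a direct summand of $\Omega_{A_{\mathfrak p}}$ of rank $r$. So the restrictions of its elements to $H$ span a space of dimension at least $r-1$. Let $\beta=\sum b_ida_i$ be one of its elements. Then $X_\beta$ preserves the finite $A_{\mathfrak p}$-modules $\mathcal{F}_jR_{\mathfrak p}$, so its eigenvalues $b_i$ lie in $A'_H$. Hence the $da_i|_H$ span a space of dimension at least $r-1$. This is the first claim.

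On the normalized fibre square of $\Spec\tilde R$ over $A'_H$, take a prime divisor dominating both $E$ and $E'$. The two pullbacks of $\omega$ are regular along it. By (\ref{form}) their difference is $\sum da_i\wedge d\log(t_i/t'_i)$. The vanishing of its residue is the second claim.
\qed

\vspace{3mm}

So the convex hull of the $\nu_E$ is a segment or a point. Let $\pm\alpha_H$ be the difference of its ends. Then
\begin{equation}\label{ord}
\ord_H(t^\lambda)=(\text{a linear function of }\lambda)-\tfrac12|\langle\alpha_H,\lambda\rangle| .
\end{equation}

\subsection{The rank is at most the embedding codimension}\label{3.3}

For homogeneous $H$, let $\deg H>0$ be the leading coefficient at $1$ of the Hilbert series of $A'/H$, divided by that of $A'$. Then $\sum_Hv_H(f)\deg H=\deg f$ for homogeneous $f\in K'$. Here and below, $H$ runs over the homogeneous prime divisors. Put
\begin{equation}\label{norm}
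\|\lambda\|=\frac12\sum_H|\langle\alpha_H,\lambda\rangle|\deg H .
\end{equation}

\begin{prop}\label{rank}
We have $\ell\ge2r$ and $r\le c$. If $\ell>0$, then $r>0$ and the minimum of $\|\lambda\|$ on $\Lambda\setminus0$ is unbounded.
\end{prop}

{\em Proof.} If $\ell=0$ then $r=0$, so assume that $\ell>0$. The large generators are nonzero in $R_\infty$, because $I_\infty\subset(x)^2$. They are not nilpotent in the graded ring $R_\infty\otimes K$, so $r>0$.

Over $\K$, choose homogeneous weight vectors $\bar u_1,\dots,\bar u_p\in R_\infty\otimes A'$ of positive $\eta$-degree which minimally generate $R_\infty\otimes K'$. Then $p\le\ell$. Their degrees $D_s$ are unbounded. Let $D=\min D_s$.

After specializing, let $\lambda_s\in\Lambda$ be the weight of $\bar u_s$. Let $u_s\in K'[t^{\pm1}]$ be the weight vector whose symbol in $\gr R\otimes K'$ is $\bar u_s$. Call an expression $\lambda=\sum m_s\lambda_s$ with $m_s\in\Z_{\ge0}$ {\em admissible} if $\prod\bar u_s^{m_s}\ne0$. Every $\lambda\in\Lambda$ has an admissible expression. We claim that there is a homogeneous $0\ne\delta\in A'$ of bounded degree such that
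\begin{equation}\label{bounds}
\ord_H(u_s)\ge-C\frac{D_s}{D}\,v_H(\delta),\qquad\ord_H\Big(\prod u_s^{m_s}\Big)\le v_H(\delta)\sum m_s
\end{equation}
for all $H$ and all admissible expressions.

For the first inequality, put $\zeta_{Z,i}=X_{da_{Z,i}}$. Choose $\delta$ over $\K$ so that it clears the denominators of the $da_{Z,i}$. Then $\delta\zeta_{Z,i}$ preserves the image $R'$ of $R\otimes A'$ in $K'[t^{\pm1}]$. Lift $\bar u_s$ to a homogeneous element of $R'$. Its component of weight $\lambda_s$ is $u_s$.

Each other weight of the lift is the weight of a nonzero monomial in the $\bar u$'s with at most $CD_s/D$ factors. This monomial is nonzero on some $Z$. The eigenvalues of $\zeta_{Z,1},\dots,\zeta_{Z,r}$ on it determine the weight, and they are integers of absolute value at most $CD_s/D$. Apply to the lift the product of the operators $\zeta_{Z,i}-j$, over all $Z$, all $i$ and all integers $j$ in this range, omitting the factors that kill $u_s$. The result is a nonzero constant multiple of $u_s$. So $\delta^qu_s\in R'$ for some $q\le CD_s/D$.

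For the second inequality, choose over $\K$ a point $z_Z$ in the open orbit of each $Z$. Using the grading $\eta$, we can make its coordinates integral over $A$. Each nonzero value $\bar u_s(z_Z)$ divides its norm to $A$. Multiply $\delta$ by the top homogeneous components of these norms. Then $v(\bar u_s(z_Z))\le v_H(\delta)$ for every extension $v$ of $v_H$.

Let $u=\prod u_s^{m_s}$ have a symbol $\bar u$ which is nonzero on $Z$, and write $\ord_H(u)=j/q$. Then $u^q/\varpi^j$ is integral over $R\otimes A'_H$. So there is $0\ne b\in A'_H$ such that $b(u^q/\varpi^j)^i\in R\otimes A'_H$ for all $i$. As $\gr R$ is torsion-free, $b(\bar u^q/\varpi^j)^i\in\gr R\otimes A'_H$. Evaluating at $z_Z$ and letting $i\to\infty$, we get $j/q\le v(\bar u(z_Z))$. This proves (\ref{bounds}).

For a homogeneous vector $u$ of weight $\lambda$, the number
$$\phi(\lambda)=\deg u-\sum_H\ord_H(u)\deg H$$
depends only on $\lambda$. By (\ref{ord}), $\phi(\lambda)-\|\lambda\|$ is linear. Fix $0<\epsilon<1/5$. For almost all $k$, (\ref{bounds}) gives
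$$\phi(\lambda_s)\le(1+\epsilon)D_s,\qquad\phi(\lambda)\ge(1-\epsilon)\sum m_sD_s$$
for every admissible expression. Since $2\|\lambda\|=\phi(\lambda)+\phi(-\lambda)$, we get $\|\lambda\|\ge(1-\epsilon)D$ on $\Lambda\setminus0$. This proves the last assertion, and it shows that $\|\cdot\|$ is a norm. We also get $\|\lambda_s\|\ge\frac12(1-\epsilon)D_s$, and so
$$\sum m_s\|\lambda_s\|-\|\lambda\|=\sum m_s\phi(\lambda_s)-\phi(\lambda)\le2\epsilon\sum m_sD_s\le5\epsilon\sum m_s\|\lambda_s\| .$$

Let $\mathcal{B}$ be the unit ball of the norm, and let $\mathcal{P}$ be the convex hull of $0$ and the $p$ points $\lambda_s/\|\lambda_s\|$. The last inequality says that $(1-5\epsilon)\mathcal{B}\subset\mathcal{P}\subset\mathcal{B}$. By John's theorem, there are coordinates in which $\mathcal{B}$ lies between the Euclidean balls of radii $1$ and $\sqrt r$. Passing to the limit in $k$, we obtain a centrally symmetric polytope of dimension $r$ with at most $p$ vertices. Therefore $\ell\ge p\ge2r$.

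Finally, $2n+c-\ell=N-\ell\ge\dim A=2n-r$. So $c\ge\ell-r\ge r$.
\qed

\section{Bounded embedding codimension}\label{4}

We prove Theorem \ref{main} in Subsection \ref{4.1} and Theorem \ref{finite} in Subsection \ref{4.2}.

\subsection{The dimension is bounded}\label{4.1}

Let $X_k$ be a sequence as in Section \ref{3}. We denote its rank by $r(X)$ and put
$$\Sigma(X)=\sum_{x_i\ \mathrm{small}}(d_i-1).$$
This integer is the same for almost all $k$. Choose minimal leaves $L_k\subset X_k$, of dimension $2m$, and standard models $W_k$ of their slices. Then $W_k$ is again such a sequence.

\begin{lem}\label{mono}
We have $r(W)\le r(X)$. If equality holds, then $\bar L_k\to\Spec A_k$ is finite for almost all $k$.
\end{lem}

{\em Proof.} Choose general points $p_k\in L_k$, and identify the completion of $X_k$ at $p_k$ with that of $\C^{2m}\times W_k$. Let $S$ be the graded domain whose pieces are the ultraproducts of those of $\C[\C^{2m}\times W_k]$. It is a polynomial ring in $2m$ variables over the algebra $A_\infty$ of the sequence $W_k$, so $\dim S=2n-r(W)$. Expansion at $p_k$ gives a Poisson homomorphism
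$$\psi:A_\infty\to\hat S .$$

The grading valuation of $\C^{2m}\times W_k$ has log discrepancy $2n$. By Lemma \ref{lct} (2), $\psi(f)$ has order at most $2nd$ whenever $0\ne f\in(A_\infty)_{\le d}$. Comparing the growth in $d$, we see that the initial forms of the $\psi(f)$ span a subalgebra of $S$ of transcendence degree at least $\dim A_\infty$. So $r(W)\le r(X)$.

Suppose that equality holds. Let $q\in A_\infty$ be a homogeneous Casimir element of positive degree. If $q$ is nonzero on almost all $L_k$, then $dq$ is nonzero on $T_{p_k}L_k$ by Euler's identity. So $\psi(q)$ has a nonzero component $y$ of degree one. The nonzero derivation $\{y,-\}$ of $S$ kills all the initial forms above. This is impossible, because $S$ is algebraic over them. Thus $q$ vanishes on almost all $L_k$.

Let $\mathfrak{b}\subset\gr R$ be the graded ideal associated with the ideal of $\bar L$. It is a Poisson ideal. By what we just proved, it contains the non-leading coefficients of the minimal polynomial of each $h_Y$ in (\ref{eta}). So $h_Y$ lies in the radical of the ideal generated by $\mathfrak{b}$ on the normalization of $Y$. The derivations $\{x_i,-\}$ extend to the normalization \cite{S} and preserve this radical. Hence it contains $\{h_Y,x_i\}=\eta_ix_i$. The large generators are therefore nilpotent modulo $\mathfrak{b}$. So $\gr\C[\bar L]$ is finite over $A$, and so is $\C[\bar L]$.
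\qed

\begin{prop}\label{small}
If $r(W)=r(X)$ and $c(W)=c(X)$, then $\Sigma(W)=\Sigma(X)$.
\end{prop}

{\em Proof.} Let $L^\circ\subset L$ be the open set where the Hamiltonian fields of $A$ span $T_L$. This is also the set where $L\to\Spec A$ is an immersion, so it is nonempty by Lemma \ref{mono}. Its complement is stable under these fields. Suppose that the complement contains a divisor, with local equation $f$. Then $X_{df}$ is a nonzero field tangent to the divisor, and it kills $A$ there. This contradicts finiteness. So the complement has codimension at least two, and $[L^\circ/\C^*]$ receives a nonconstant map from a projective curve. We use this curve to define degrees.

Call a sequence of bundles {\em bounded} if their ranks and their Harder--Narasimhan slopes on the curves are bounded. Duals, tensor products and exterior powers of bounded bundles are bounded. So are the kernels of maps between them.

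Group the generators of $R$ into {\em blocks}, where $x_i$ and $x_j$ are in the same block if $d_i-d_j$ is bounded. Order the blocks by size of degree. If $f$ is a small generator, then $\{f,x_i\}$ involves no block higher than that of $x_i$. So the blocks define a filtration of $\Omega=\bigoplus\OO\,dx_i$ which is invariant under $\C\xi\ltimes A$. Its first step $\Omega_0$ is spanned by the differentials of the small generators.

Let $\E_b$, $b\ge1$, be the other graded pieces, and let $e_b$ be the degree of one generator in the $b$-th block. Let $\E_0\subset\Omega_0$ consist of the forms vanishing on $T_L$, and put $e_0=0$. The bundle $\E_0$ is the kernel of the Poisson matrix $\Omega_0\to\Omega_0^*(-2)$. So all the bundles $\E_b(e_b)$ are bounded. We claim that every invariant subbundle $V\subset\E_b$ satisfies
\begin{equation}\label{sub}
\deg V\ge-e_b\rk V-C .
\end{equation}

Put $\E=\bigwedge^{\rk V}(\E_b(e_b))$ and $\mathcal{M}=\det(V(e_b))\subset\E$. The Lie derivative $\nabla_f$ along $X_{df}$ satisfies $\nabla_{ff'}=f\nabla_{f'}+f'\nabla_f$ on each $\E_b$, for $f,f'\in A$. Indeed, on a form $\beta$ the error term is $\beta(X_{df})df'+\beta(X_{df'})df$. It lies in $\Omega_0$, and it is zero if $\beta\in\E_0$. So the fields $a\xi+X_{df}$ vanishing at a point act on the fibre of $\E$ through the bounded bundle
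$$\mathfrak{i}=\ker\big(\OO\oplus\Omega_0(2)\to T_L\subset\Omega_0^*\big),\qquad(a,\beta)\mapsto a\xi+X_\beta .$$

Let $\E'\subset\E$ be the invariant subbundle on which $\mathfrak{i}$ acts by the same character as on $\mathcal{M}$. It is the kernel of a map $\E\to\E\otimes\mathfrak{i}^*$, so it is bounded. Lemma \ref{zero} applies to $\mathcal{M}^{\rk\E'}\otimes(\det\E')^{-1}$. So $\deg\mathcal{M}$ is the slope of $\E'$, and (\ref{sub}) follows.

Let $U\subset\Omega$ be the subbundle spanned by the differentials of the large generators of $W$. Its graded pieces $V_b$ are invariant subbundles of the $\E_b$. By Lemma \ref{conserve}, the number $\deg U+\sum_be_b\rk\E_b$ is bounded. Together with (\ref{sub}), this gives
$$\sum_be_b(\rk\E_b-\rk V_b)\le C .$$
For $b\ge1$ the number $e_b$ is unbounded, so $V_b=\E_b$. In other words, $\Omega_0+U=\Omega$ on $L^\circ$.

Take the points $p_k$ in $L_k^\circ$, and let $p\in\Spec A_\infty$ be the limit of their images. The cotangent space of $\hat S$ is the ultraproduct of the fibres of $\Omega/U$. So $\psi$ induces a surjection from the completion of $A_\infty$ at $p$ onto $\hat S$. This completion is a domain, because $A_\infty$ is normal, and it has the same dimension as $\hat S$. So the surjection is an isomorphism.

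The equations of $X$ have zero differential along $L$. Hence the cotangent space of $A_\infty$ at $p$ has dimension $\rk\Omega_0$. It follows that $\rk\Omega_0=\rk(\Omega/U)$, so $\Omega=\Omega_0\oplus U$. Comparing ranks and degrees, we see that $X$ and $W$ have the same number of large generators, with the same sum of degrees. The proposition now follows from the last equality of Lemma \ref{conserve}.
\qed

\vspace{4mm}

{\em Proof of Theorem \ref{main}}\\
Suppose that the theorem is false. By Proposition \ref{standard} there are standard varieties $X_k$ with $c(X_k)\le c$ and $\dim X_k\to\infty$. Starting from $X_k$, pass repeatedly to the slice to a minimal leaf, until a point is reached. Number the resulting standard varieties from the point upwards:
$$W_{k,0}=\mathrm{pt},\quad W_{k,1},\quad W_{k,2},\quad\dots,\quad X_k .$$
By Lemma \ref{step}, $\dim W_{k,j}$ is bounded for each fixed $j$. So the lengths of the chains tend to infinity, and for every $j\ge1$ we get a sequence $W_j=(W_{k,j})_k$ as in Section \ref{3}.

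The numbers $c(W_j)$ and $r(W_j)$ are nondecreasing in $j$, the latter by Lemma \ref{mono}. Both are at most $c$, the latter by Proposition \ref{rank}. So they are constant for large $j$. By Proposition \ref{small}, $\Sigma(W_j)$ is then constant as well. On the other hand, (S2) shows that $\Sigma(W_j)$ is at least the number of small generators, so
$$\Sigma(W_j)\ge\dim W_j-r(W_j)\ge2j-c .$$
This is a contradiction.
\qed

\subsection{Unbounded degrees force unbounded Kleinian slices}\label{4.2}

We return to a single sequence $X_k$ as in Section \ref{3}, and assume that $\ell>0$. Call a homogeneous prime divisor $H$ a {\em wall} if $\alpha_H\ne0$. We then write $\alpha_H=l_H\alpha_H^0$, where $\alpha^0_H\in\Lambda^*$ is primitive and $l_H>0$.

Let $\iota$ generate the inertia group of a wall $H$ over $A$, and let $e$ be its order. The group acts faithfully on the lattice $\{a_\nu\}\cong\Lambda^*$, and $\iota a_\nu-a_\nu$ vanishes on $H$. By Lemma \ref{segment}, either $e=1$, or $e=2$ and $\iota$ is a reflection with $\iota\alpha_H=-\alpha_H$.

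\begin{lem}\label{length}
The ends of the segment of a wall $H$ lie in $\Lambda^*$. If the Kleinian slices of $X$ have Milnor number at most $\mu$, then $l_H\le2\mu+3$.
\end{lem}

{\em Proof.} By (\ref{form}), we have $\omega^n=\Psi\wedge d\log t_1\wedge\dots\wedge d\log t_r$, where $\Psi$ is a top form on $K'$. Up to a constant, $\Psi=da_1\wedge\dots\wedge da_r\wedge\omega^{n-r}$. This form is regular along every $E$, so $\Psi$ has log order $o\ge1$ along $H$.

A divisorial valuation of $K'(t)$ extending $v_H$ therefore gives $\omega^n$ log order at least $o$. Equality holds exactly for the log canonical places of the toric log volume form. These are the monomial valuations
$$v_\nu\Big(\sum c_\lambda t^\lambda\Big)=\min_\lambda\big(v_H(c_\lambda)+\langle\nu,\lambda\rangle\big).$$

Let $\nu_E$ be an end of the segment. Let $m_E$ be the multiplicity of the image of $E$ in the fibre of $X$ over $\mathfrak{p}$. The log order of $\omega^n$ along $v_E$ is $e/m_E$. If $e=2$ and $m_E=1$, then $X$ is smooth over $A_{\mathfrak p}$ at the generic point of this image, so $\iota$ fixes $E$. This is impossible, since $\iota$ reverses the segment. So $e/m_E\le1$. It follows that $m_E=e$, that $o=1$, and that $v_E$ is monomial. By Abhyankar's lemma $v_E$ has integer values, so $\nu_E\in\Lambda^*$.

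For $f\in\tilde R$, the function $\nu\mapsto v_\nu(f)$ is concave, and it is nonnegative at both ends of the segment. So the valuations $v_\nu$ at the $l_H-1$ interior lattice points have a centre on $\Spec\tilde R$, and it is the same for all of them. They have integer values and log discrepancy $1$, so they define crepant divisors over $X$. The decomposition group of $H$ preserves the segment, so we get at least $(l_H-1)/2$ distinct divisors. If $l_H\ge4$, the common centre is therefore not a divisor.

For $\lambda\in\alpha_H^\perp\cap\Lambda$, the element $t^\lambda\varpi^{-\langle\nu_E,\lambda\rangle}$ is a unit of $\tilde R\otimes_{A'}A'_H$. These units give $r-1$ functions on the centre which are algebraically independent over $H$. So the centre has codimension exactly two. At its generic point $X$ has a Kleinian slice, whose Milnor number is at least $(l_H-1)/2$.
\qed

\vspace{3mm}

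Let $\Lambda_Z\subset\Lambda$ be the character lattice of $G_Z$, and let $\sigma_Z$ be the cone spanned by the weights of the functions on $Z$. The pair $(\Lambda_Z,\sigma_Z)$ is specialized from $\K$, so it does not depend on $k$. Its position in $\Lambda$ may depend on $k$. Every element of $\Lambda$ is a weight of some $Z$.

\begin{lem}\label{direction}
For each $Z$ there is a finite subset of $\Lambda_Z^*\setminus0$, independent of $k$, with the following property. If $H$ is a wall and $\alpha_H^\perp\cap\sigma_Z$ has dimension $r-1$, then $\alpha_H$ is proportional to an element of this set.
\end{lem}

{\em Proof.} Since $\sigma_Z$ has finitely many facets, we may assume that $\alpha_H^\perp$ meets its interior.

Suppose that $e=2$. We first note that a rational interior point $\lambda$ of $\sigma_Z$ lies in no other cone $\sigma_{Z'}$. Indeed, take a weight vector which vanishes on $Z'$ but not on $Z$. The weight spaces of $\gr R\otimes K'$ are lines, and this vector divides the generator of the weight space of some multiple of $\lambda$. So no multiple of $\lambda$ is a weight of $Z'$. Now $\iota$ fixes $\alpha_H^\perp$ pointwise, so $\iota Z=Z$. The action of the stabilizer of $Z$ on $\Lambda_Z^*$ is specialized from $\K$, and it contains finitely many reflections.

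Suppose that $e=1$. Then $R\otimes A'_H$ is normal and stable under the $X_{da_i}$. So it is the sum of its weight spaces, and taking symbols identifies them with the weight spaces of $\gr R\otimes A'_H$. A weight vector generates its weight space if and only if its $\ord_H$ is zero.

The algebra $\gr R\otimes A'_H$ is generated by the weight components of the $x_i$. The components which are nonzero on $Z$ have weights in a finite subset of $\Lambda_Z$ independent of $k$. Let $\lambda\in\alpha_H^\perp$ be a weight of $Z$. Its weight space is generated by a product of such components. The lifts of the factors have $\ord_H\ge0$, and their product has $\ord_H=0$. By (\ref{ord}), the weights of all the factors lie in $\alpha_H^\perp$. So $\alpha_H^\perp$ is spanned by elements of the finite subset.
\qed

\vspace{3mm}

The last lemma is combinatorial. Let $\mathcal{A}\subset\Lambda^*$ be a finite set of primitive vectors spanning $\Lambda^*_{\mathbb Q}$. Write $g\sqsubseteq\lambda$ if $\alpha(g)$ lies between $0$ and $\alpha(\lambda)$ for all $\alpha\in\mathcal{A}$. The minimal elements of $\Lambda\setminus0$ for this order form the {\em Graver basis} $\mathcal{G}$ \cite{G}. Every $\lambda$ is a sum of elements $g\in\mathcal{G}$ with $g\sqsubseteq\lambda$.

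\begin{lem}\label{graver}
We have $|\alpha(g)|\le(3|\mathcal{G}|)^{|\mathcal{G}|}$ for all $\alpha\in\mathcal{A}$ and $g\in\mathcal{G}$.
\end{lem}

{\em Proof.} Let $1=v_1<v_2<\cdots$ be the positive values of $\alpha$ on $\mathcal{G}=-\mathcal{G}$. It suffices to show that $v_{i+1}\le3|\mathcal{G}|v_i$. Suppose not. Take $g\in\mathcal{G}$ with $\alpha(g)=v_{i+1}$, and put $\mathcal{G}'=\{g'\in\mathcal{G}\mid0<\alpha(g')\le v_i\}$.

For $g'\in\mathcal{G}'$, a decomposition of $g-g'$ as above has at least $3|\mathcal{G}|$ terms from $\mathcal{G}'$. So $3g''\sqsubseteq g-g'$ for some $g''\in\mathcal{G}'$. Iterating, we find a periodic sequence $g_j\in\mathcal{G}'$ with $3g_{j+1}\sqsubseteq g-g_j$.

For $\beta\in\mathcal{A}$, put $M=\max_j|\beta(g_j)|$. Then $3M\le|\beta(g)|+M$, so $M\le|\beta(g)|/2$. Hence $\beta(g-g_j)$ has the sign of $\beta(g)$, and $\beta(g_{j+1})$ lies between $0$ and $\beta(g)$. Thus $g_{j+1}\sqsubseteq g$, contrary to the minimality of $g$.
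\qed

\vspace{4mm}

{\em Proof of Theorem \ref{finite}}\\
Suppose that there are infinitely many such singularities. By Proposition \ref{standard} and Theorem \ref{main}, we get a sequence of pairwise non-isomorphic standard varieties $X_k$ with fixed $n$ and $N$. By \cite{N2}, only finitely many conical symplectic varieties of a given dimension are generated in degrees below a given bound. So $\ell>0$.

The cones $\sigma_Z$ cover $\Lambda_{\mathbb R}$, so Lemma \ref{direction} applies to every wall $H$ for some $Z$. Thus $\alpha_H$ is proportional to one of finitely many fixed cocharacters $\nu$ of the tori $G_Z$. We have $da_\nu|_H=0$ by Lemma \ref{segment}, and so $a_\nu|_H=0$ by homogeneity. Each $a_\nu$ has degree $2$. Hence the sum of $\deg H$ over all walls is bounded.

Let $\mathcal{A}$ be the set of the $\alpha^0_H$. It spans $\Lambda_{\mathbb Q}^*$ because $\|\cdot\|$ is a norm. By Lemma \ref{direction}, its hyperplanes cut each $\sigma_Z$ into cones taken from a finite list independent of $k$. An element of $\mathcal{G}$ lies in the intersection of some $\Lambda_Z$ with one of these cones, and it is indecomposable in that monoid. So $|\mathcal{G}|$ is bounded.

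Take $g\in\mathcal{G}$. The numbers $\langle\alpha_H^0,g\rangle$ are bounded by Lemma \ref{graver}, and the lengths $l_H$ are bounded by Lemma \ref{length}. By (\ref{norm}), $\|g\|$ is bounded. This contradicts Proposition \ref{rank}.

A terminal singularity is smooth in codimension two, so it has no Kleinian slices. This gives the last assertion.
\qed

\end{document}
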